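\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand\finbox{~\hfill$\Box$}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\OmC}{\Omega_{\mathcal C}}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\HA}{\mathcal H_A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sE}{\mathsf E}

\begin{document}
{\centering\bfseries
{\Large On double coverings of the sphere: a Friedland--Hayman inequality and the optimal regularity of two-valued harmonic functions}
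\par\medskip\mdseries\small \par}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Helffer, Hoffmann-Ostenhof and Terracini found the minimal $3$-partition of $\Sp^2$ by means of the double covering branched at two antipodal points. We prove that this covering is extremal. For any double covering of any open subset of $\Sp^n$, the first two antisymmetric characteristic exponents satisfy $\alpha_1+\alpha_2\geq 1$, and we determine the equality cases. The inequality holds on every closed manifold with $\Ric\geq n-1$. As a consequence, Almgren's two-valued Dirichlet minimizers are of class $C^{0,1/2}$, with gradient in weak $L^4$, in every dimension and codimension. Both exponents are optimal.
\end{abstract}

\section{Introduction}

Behind the work of Friedland and Hayman \cite{FrHa}, the conjecture of Bishop \cite{Bis} and the paper \cite{HHOT} of Helffer, Hoffmann-Ostenhof and Terracini lies one question: what is the least order of vanishing that the topology imposes on a harmonic function? For two disjoint cones, the Friedland--Hayman inequality says that the two orders add up to at least $2$. For three cones and a common order, the answer is $3/2$. This was proved in $\R^3$ in \cite{HHOT}, and in higher dimension in \cite{ST,OV}.

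The harmonic function attached to three cones is two-valued, and it lives on a double covering. The method of \cite{HHOT} is to show first that the covering can be taken branched at two antipodal points, and then to compute its spectrum. In most problems involving two-valued functions, however, the branch set is an unknown closed set which cannot be moved into a convenient position. Our aim is a sharp spectral inequality which requires no information on this set.\\

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$, and let $\Om\subset M$ be open and nonempty. Let $\Pi:\OmC\to\Om$ be a \textbf{double covering}, with deck involution $\mathcal I$. Neither $\Om$ nor $\OmC$ is assumed connected, and $\pa\Om$ is arbitrary. A function $f$ on $\OmC$ is \textbf{antisymmetric} if $f\circ\mathcal I=-f$. We denote by $\la_1^A\leq\la_2^A\leq\dots$ the eigenvalues of the Dirichlet Laplacian of $\OmC$ on antisymmetric functions. The \textbf{characteristic exponents} $\alpha_j\geq0$ are defined by
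\begin{equation}\label{defalpha}
\la_j^A=\alpha_j(\alpha_j+n-1)\,.
\end{equation}
For $M=\Sp^n\subset\R^{n+1}$, they are the degrees of the homogeneous two-valued harmonic functions on the cone over $\Om$ which have the monodromy of $\Pi$ and vanish on the boundary. We write $z=x_1+ix_2$.

\begin{theorem}\label{thFH}~\\
Assume that $\Ric\geq n-1$ on $M$. Then, for every open set $\Om\subset M$ and every double covering of $\Om$,
\begin{equation}\label{FH}
\alpha_1+\alpha_2\geq 1\,.
\end{equation}
If $M=\Sp^n$ and equality holds, then $\Om$ has full measure and one of the following occurs:
\begin{enumerate}
\item[(i)] the covering is trivial, $\alpha_1=0$ and $\alpha_2=1$;
\item[(ii)] up to a rotation, $\Om\subset\{z\neq0\}$, the covering is the one defined by $z^{1/2}$, and $\alpha_1=\alpha_2=\frac12$.
\end{enumerate}
Equality does hold for the trivial covering of $\Sp^n$, and for the covering of $\Sp^n\cap\{z\neq0\}$ defined by $z^{1/2}$.
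\end{theorem}

For the trivial covering of $M$, \eqref{FH} is the inequality of Lichnerowicz. In general, $\la_1^A$ can be arbitrarily small, and the theorem gives the sharp bound
\begin{equation}\label{la2}
\la_2^A\geq\tfrac12\left(n-\tfrac12\right).
\end{equation}

\begin{remark}~\\
When $\Om$ is $\Sp^2$ minus finitely many branch points, the $\la_j^A$ are the eigenvalues of the Aharonov--Bohm operator with flux $\frac12$ at these points \cite{HHOO}. They are the $\mathbb Z/2$ eigenvalues studied by Taubes and Wu \cite{TW}. Whatever the number and the position of the poles, the second eigenvalue is thus at least $\frac34$, with equality only for two antipodal poles.
\end{remark}

The main application is to Almgren's multi-valued minimizers of the Dirichlet energy, which describe the branching of area-minimizing currents \cite{Alm,DLS}. Almgren proved that a $Q$-valued minimizer on a domain of $\R^m$ is H\"older continuous, with some positive exponent depending on $m$ and $Q$. For $m=2$ the optimal exponent is $1/Q$, see \cite[Theorem 0.9]{DLS}, and the optimal integrability of the gradient is also known \cite{Spa}. As far as we know, the optimal exponent had not been determined in arbitrary dimension for any $Q\geq2$. We settle the case $Q=2$. The definitions are recalled in Section \ref{s2}.

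\begin{theorem}\label{thDir}~\\
Let $m\geq2$, $N\geq1$, and let $f$ be a two-valued Dirichlet minimizer on the unit ball $B_1\subset\R^m$, with values in $\R^N$. Then
\begin{equation}\label{holder}
[f]_{C^{0,1/2}(B_{1/2})}\leq C\,\Big(\int_{B_1}|\nabla f|^2\Big)^{1/2},
\end{equation}
where $C$ depends only on $m$. Moreover $|\nabla f|\in L^{4,\infty}_{\rm loc}(B_1)$, and so $f\in W^{1,p}_{\rm loc}$ for all $p<4$.
\end{theorem}

The minimizer $\pm z^{1/2}$ shows that the exponent $\frac12$ cannot be increased and that $p=4$ cannot be reached.

The closest earlier results concern two-valued functions which solve, in addition, a first order system. Simon and Wickramasekera \cite{SW} proved that $C^{1,\mu}$ two-valued harmonic functions are $C^{1,1/2}$; this is the case where $f$ is a gradient. Li, Parise and Zhang \cite[Proposition 2.8]{LPZ} treat the minimal order of vanishing of $\mathbb Z/2$ harmonic spinors, using the Dirac equation. A general minimizer has no such structure.\\

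Both theorems rest on the next two statements. The space $\HA(\Om,\mu)$ of antisymmetric $H^1_0$ functions is defined in Section \ref{s2}.

\begin{proposition}\label{propBE}~\\
Let $(X,g)$ be a Riemannian manifold without boundary, in which any two points are joined by a minimizing geodesic. Let $d\mu=e^{-V}d{\rm vol}$, where $V$ is smooth and $\Ric+\nabla^2V\geq g$. For every double covering of an open set $\Om\subset X$, and all $f_1,f_2\in\HA(\Om,\mu)$ which are orthonormal in $L^2(\mu)$,
\begin{equation}\label{BE}
\int_\Om\big(|\nabla f_1|^2+|\nabla f_2|^2\big)\,d\mu\geq1\,.
\end{equation}
\end{proposition}

\begin{proposition}\label{propfreq}~\\
Let $\pm\vp\not\equiv0$ be a two-valued minimizer on $\R^m$ with values in $\R^N$, homogeneous of degree $\alpha>0$. Then $\alpha\geq\frac12$. If $\alpha=\frac12$, then, up to a rotation of $\R^m$,
$$
\pm\vp=\pm{\rm Re}\,(c\,z^{1/2})\,,\quad\mbox{with } c\in\mathbb C^N\setminus\{0\}\,,\ \textstyle\sum_jc_j^2=0\,.
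$$
\end{proposition}

The proof is organized as follows.
\begin{enumerate}
\item From two antisymmetric eigenfunctions we form the Slater determinant $\phi_1(x)\phi_2(y)-\phi_2(x)\phi_1(y)$. Its absolute value is a function on $\Om\times\Om$ which vanishes on the diagonal. The covering is no longer visible.
\item We divide by a function of $d(x,y)$ and look at a maximum point. The mixed second derivatives do not vanish there. By Pl\"ucker's identity, they are controlled by the Wronskian $\phi_1\nabla\phi_2-\phi_2\nabla\phi_1$, and the Wronskian is bounded by the maximum itself. This gives Proposition \ref{propBE} in Section \ref{s3}.
\item In Section \ref{s4}, we apply the result to the cone over $M$ with a Gaussian weight, and obtain \eqref{FH}.
\item A homogeneous minimizer must have two independent components. This leads in Section \ref{s5} to Proposition \ref{propfreq} and Theorem \ref{thDir}.
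\item Conversely, a scaling argument shows that the extremals of \eqref{FH} on $\Sp^n$ give minimizers. This yields the equality cases in Section \ref{s6}.
\end{enumerate}

The two-point maximum principle goes back to the reflection coupling of Kendall \cite{Ken}. We use it in the form given by Andrews and Clutterbuck \cite{AC} and Andrews and Ni \cite{AN}, who apply it to $u(y)-u(x)$. Slater determinants appear, for another purpose, in the last remark of \cite{HHOT}. The use of Gaussian space for the Friedland--Hayman inequality is due to Beckner, Kenig and Pipher, see \cite[Chapter 12]{CS}. The new ingredient is the treatment of the mixed derivatives in Step 2.

In the last section, we explain how \eqref{FH} contains the value of the minimal $3$-partition energy found in \cite{HHOT}, and we list what is not proved here.

\section{Definitions, notations and known results}\label{s2}

\paragraph{Antisymmetric functions.}~\\
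If $f_1,f_2$ are antisymmetric, then $|f_1|$, $f_1f_2$ and $\nabla f_1\cdot\nabla f_2$ are functions on $\Om$, and we always integrate them over $\Om$. Near a point of $\Om$, the choice of a sheet identifies $f_1$ and $f_2$ with ordinary functions. Changing the sheet changes both signs. We denote by $\HA(\Om,\mu)$ the completion of the antisymmetric functions of $C_c^\infty(\OmC)$ for the norm $(\int_\Om(|\nabla f|^2+f^2)\,d\mu)^{1/2}$.

When $\Om\subset M$ and $\mu$ is the volume, $\HA$ embeds compactly in $L^2$. Indeed $|f|$, extended by zero, lies in $H^1(M)$, so a bounded sequence of $\HA$ is bounded in $L^p$ for some $p>2$. It then suffices to apply Rellich's theorem on compact parts of $\OmC$. The $\la_j^A$ are the eigenvalues of the form $\int|\nabla f|^2$ on $\HA$.

\paragraph{Two-valued functions.}~\\
We follow \cite{DLS}. A two-valued function takes its values in the space of unordered pairs of points of $\R^N$. It can be written $f=\{h+\vp,h-\vp\}$, where $h$ is single-valued and $\pm\vp=\{\vp,-\vp\}$ is defined up to sign. If $f\in W^{1,2}$, then
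\begin{equation}\label{split}
|\nabla f|^2=2|\nabla h|^2+2|\nabla\vp|^2\quad\mbox{a.e.}
\end{equation}
Quadratic expressions in $\vp$ and $\nabla\vp$ are well defined, and $\nabla\vp=0$ a.e. on $\{\vp=0\}$. We call $f$ a \textbf{minimizer} if, on every ball compactly contained in its domain, it minimizes $\int|\nabla f|^2$ among two-valued $W^{1,2}$ functions with the same trace. By \eqref{split}, $\pm\vp$ is a minimizer as soon as it is minimizing among functions of the form $\pm\psi$. We set
$$
H(x_0,r)=\int_{\pa B_r(x_0)}|\vp|^2\,,\qquad
\nu(x_0,r)=\frac{r}{H(x_0,r)}\int_{B_r(x_0)}|\nabla\vp|^2\,.
$$
The following facts are due to Almgren. See \cite[Theorem 0.9 and Chapter 3]{DLS}.

\begin{theorem}\label{thAlm}~\\
Let $f=\{h+\vp,h-\vp\}$ be a minimizer on an open set $U\subset\R^m$.
\begin{enumerate}
\item[(a)] $f$ is continuous, $h$ is harmonic and $\pm\vp$ is a minimizer.
\item[(b)] The tensor $|\nabla\vp|^2\delta_{ab}-2\,\pa_a\vp\cdot\pa_b\vp$ is divergence free in the sense of distributions.
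\item[(c)] Assume that $\vp(x_0)=0$ and that $\vp$ does not vanish identically near $x_0$. Then, for $0<r<\dist(x_0,\pa U)$, we have $H(x_0,r)>0$, the frequency $\nu(x_0,r)$ is nondecreasing, and
\begin{equation}\label{logH}
\frac{d}{dr}\log\big(r^{1-m}H(x_0,r)\big)=\frac{2\nu(x_0,r)}{r}\,.
\end{equation}
If $\nu(x_0,\cdot)$ is constant, then $\pm\vp$ is homogeneous of this degree about $x_0$.
\item[(d)] Under the same assumption, $\nu(x_0,0^+)>0$, and there is a minimizer $\pm\psi\not\equiv0$ on $\R^m$ which is homogeneous of degree $\nu(x_0,0^+)$.
\end{enumerate}
\end{theorem}

On a ball where $\vp\neq0$, a continuous choice of sign is possible, and minimality shows that the resulting branch is harmonic. For the integrability of the gradient, and only there, we use a theorem of De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV}.

\begin{theorem}\label{thMink}~\\
Let $\pm\vp\not\equiv0$ be a minimizer on a connected open set $U$, and let $Z=\{\vp=0\}$. For every compact set $K\subset U$ there is a constant $C$ such that $|\{x\in K:\dist(x,Z)<r\}|\leq Cr^2$ for $0<r<1$.
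\end{theorem}

\section{A maximum principle for the Slater determinant}\label{s3}

\subsection{The two-point inequality}
In this subsection, $X$ is a manifold of dimension $m$ in which any two points are joined by a minimizing geodesic. We assume that $\Ric+\nabla^2V\geq Kg$ for some $K\in\R$, and we set $L=\Delta-\nabla V\cdot\nabla$.

\begin{lemma}\label{twopoint}~\\
Let $\Om\subset X$ be a relatively compact open set with smooth, possibly empty, boundary, and let $D$ be its diameter in $X$. Consider a double covering of a neighborhood of $\overline\Om$. Let $\phi_1,\phi_2$ be orthonormal antisymmetric Dirichlet eigenfunctions of $-L$ over $\Om$, with eigenvalues $\la_1,\la_2$. Let $\omega$ be smooth in a neighborhood of $[0,D]$, with
\begin{equation}\label{condomega}
\omega(0)=0\,,\quad\omega'(0)=1\,,\quad\omega''(0)<0\,,\quad\omega'>0\,.
\end{equation}
Then there exists $d\in\,]0,D]$ such that
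\begin{equation}\label{key}
\la_1+\la_2\geq\frac{2(\omega'(d)^2-1)-4\,\omega(d)\,\omega''(d)}{\omega(d)^2}+K\,\frac{d\,\omega'(d)}{\omega(d)}\,.
\end{equation}
\end{lemma}

\textbf{Proof.}~\\
The map $\Phi=(\phi_1,\phi_2)$ is smooth up to the boundary, where it vanishes. For $a,b\in\R^2$, we write $a\wedge b=a_1b_2-a_2b_1$. The function and the $1$-form
$$
S(x,y)=|\Phi(x)\wedge\Phi(y)|\,,\qquad W=\Phi\wedge d\Phi=\phi_1\,d\phi_2-\phi_2\,d\phi_1
$$
do not depend on the choice of sheets. We set
$$
C=\sup_{x,y\in\Om,\ x\neq y}\ \frac{S(x,y)}{\omega(d(x,y))}\,.
$$

\emph{Step 1. We have $0<C<\infty$ and $|W|\leq C$.}\\
Orthonormality gives $\iint S^2\,d\mu\,d\mu=2$, so $C>0$. Let $\ell=\sup|\nabla\Phi|$, and join $x$ to $y$ by a minimizing geodesic. If it stays in $\Om$, we lift it and find $|\Phi(y)-\Phi(x)|\leq\ell\,d(x,y)$ for suitable sheets. If not, we follow it from $y$ until it meets $\pa\Om$ and find $|\Phi(y)|\leq\ell\,d(x,y)$. In both cases,
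\begin{equation}\label{crude}
S(x,y)\leq\ell\,|\Phi(x)|\,d(x,y)\,.
\end{equation}
Hence $C<\infty$. Letting $y$ tend to $x$ in the definition of $C$, we get
\begin{equation}\label{Wbound}
|W(x)|\leq C\quad\mbox{for all }x\in\Om\,.
\end{equation}

\emph{Step 2. The supremum is attained.}\\
Let $(x_k,y_k)$ be a maximizing sequence which converges in $\overline\Om\times\overline\Om$. Suppose that $x_k$ and $y_k$ have the same limit $x_0$. By \eqref{crude}, $\Phi(x_0)\neq0$, so $x_0\in\Om$. Passing to the limit, we find a unit vector $e$ at $x_0$ with $|W(e)|=C$. On one sheet near $x_0$, the function
$$
t\mapsto\Phi(\exp_{x_0}(-te))\wedge\Phi(\exp_{x_0}(te))
$$
is smooth and odd. Its absolute value is therefore $2Ct+O(t^3)$ for small $t>0$. It is also at most $C\omega(2t)=2Ct+2C\omega''(0)t^2+O(t^3)$. This contradicts $\omega''(0)<0$.

So the limits $x$ and $y$ are distinct. Since $S(x,y)>0$, both lie in $\Om$.\\

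\emph{Step 3. The conditions at the maximum.}\\
We choose a sheet near $x$ and a sheet near $y$ so that $s(x',y')=\Phi(x')\wedge\Phi(y')$ is positive at $(x,y)$. This function is smooth near $(x,y)$, and
\begin{equation}\label{eqs}
(L_{x'}+L_{y'})\,s=-(\la_1+\la_2)\,s\,,\qquad s(x',y')\leq C\omega(d(x',y'))\,,
\end{equation}
with equality at $(x,y)$ in the second relation.

Let $d=d(x,y)$ and let $\sigma:[0,d]\to X$ be a minimizing geodesic from $x$ to $y$. It is allowed to leave $\Om$. Let $e_1=\sigma',e_2,\dots,e_m$ be a parallel orthonormal frame along $\sigma$. Subscripts denote covariant derivatives at $(x,y)$ in this frame, and $\omega,\omega',\omega''$ are evaluated at $d$.

Since $\omega$ is increasing, we may replace $d(x',y')$ in \eqref{eqs} by any upper bound. For small $\tau>0$, the bound $d(x',\sigma(\tau))+d-2\tau+d(\sigma(d-\tau),y')$ is smooth near $(x,y)$ and is exact at this point. It gives
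\begin{equation}\label{first}
\nabla_xs=-C\omega'e_1\,,\qquad\nabla_ys=C\omega'e_1\,.
\end{equation}
Next we move $x$ and $y$ along geodesics. For the directions $(-e_1,e_1)$, the distance at time $t$ is at most $d+2t$. Hence
$$
s_{x_1x_1}+s_{y_1y_1}-2s_{x_1y_1}\leq4C\omega''\,.
$$
For the directions $(e_i,e_i)$ with $i\geq2$, the distance is at most the length $\ell_i(t)$ of the curve $\exp_\sigma(te_i)$. We have $\ell_i(0)=d$ and $\ell_i'(0)=0$, so
$$
s_{x_ix_i}+s_{y_iy_i}+2s_{x_iy_i}\leq C\omega'\ell_i''(0)\,.
$$
The second variation formula gives $\sum_{i\geq2}\ell_i''(0)=-\int_0^d\Ric(\sigma',\sigma')$. Adding up, we obtain
\begin{equation}\label{second}
\Delta_xs+\Delta_ys+2\mathcal X\leq4C\omega''-C\omega'\int_0^d\Ric(\sigma',\sigma')\,,
\end{equation}
where $\mathcal X=\sum_{i\geq2}s_{x_iy_i}-s_{x_1y_1}$. On the other hand, by \eqref{eqs} and \eqref{first},
$$
\Delta_xs+\Delta_ys=-(\la_1+\la_2)\,C\omega+C\omega'\int_0^d\nabla^2V(\sigma',\sigma')\,.
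$$
The curvature assumption now yields
\begin{equation}\label{almost}
(\la_1+\la_2)\,C\omega\geq2\mathcal X-4C\omega''+KCd\,\omega'\,.
\end{equation}

\emph{Step 4. The mixed derivatives.}\\
Any four vectors of $\R^2$ satisfy Pl\"ucker's identity
$$
(a\wedge b)(p\wedge q)=(p\wedge b)(a\wedge q)+(a\wedge p)(b\wedge q)\,.
$$
We take $a=\Phi(x)$, $b=\Phi(y)$, $p=\pa_i\Phi(x)$ and $q=\pa_i\Phi(y)$. With $W_i=W(e_i)$, this reads
$$
s\,s_{x_iy_i}=s_{x_i}s_{y_i}+W_i(x)W_i(y)\,.
$$
Using \eqref{first}, then the Cauchy--Schwarz inequality and \eqref{Wbound}, we get
$$
s\,\mathcal X=C^2\omega'^2+\sum_{i\geq2}W_i(x)W_i(y)-W_1(x)W_1(y)\geq C^2(\omega'^2-1)\,.
$$
Since $s=C\omega$, we have $\mathcal X\geq C(\omega'^2-1)/\omega$. Together with \eqref{almost}, this is \eqref{key}.\finbox

\subsection{Proof of Proposition \ref{propBE}}
By density and the Gram--Schmidt process, we may assume that $f_1$ and $f_2$ are smooth with compact support. Their supports lie over an open set $\Om'\subset\subset\Om$ with smooth boundary. By the min-max principle, the left-hand side of \eqref{BE} is at least the sum $\la_1+\la_2$ of the first two antisymmetric Dirichlet eigenvalues over $\Om'$.

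We apply Lemma \ref{twopoint} to $\Om'$, with $K=1$ and
$$
\omega(d)=d-\eps d^2\,,\qquad0<\eps<\frac1{2D}\,.
$$
Then $\omega'^2-1=-4\eps\omega$ and $\omega''=-2\eps$, so the first term on the right of \eqref{key} vanishes identically. Hence
$$
\la_1+\la_2\geq\frac{1-2\eps d}{1-\eps d}\geq1-2\eps D\,.
$$
Letting $\eps\to0$ proves \eqref{BE}.\finbox

\section{From Gaussian space to the sphere}\label{s4}

\subsection{Proof of the inequality in Theorem \ref{thFH}}
By Myers' theorem, the diameter of $M$ is at most $\pi$. If it equals $\pi$, then $M=\Sp^n$ by Cheng's theorem \cite{Che}, and we take $X=\R^{n+1}$. Otherwise we take the cone
$$
X=\;]0,\infty[\,\times M\,,\qquad g=dr^2+r^2g_M\,.
$$
Two points of this cone subtend an angle smaller than $\pi$, so they are joined by a minimizing geodesic which avoids the vertex. In both cases $\Ric_X\geq0$, and $V=r^2/2$ satisfies $\nabla^2V=g$. Thus Proposition \ref{propBE} applies to the covering $]0,\infty[\,\times\OmC$ of $]0,\infty[\,\times\Om$.

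Let $\phi_1,\phi_2$ be orthonormal eigenfunctions for $\la_1^A,\la_2^A$, and set
\begin{equation}\label{defPhi}
\Phi_j=r^{\alpha_j}\phi_j\,.
\end{equation}
Cutting off near $r=0$ and $r=\infty$, and using $n\geq2$, we see that $\Phi_j$ belongs to the space $\HA$ of the cone. The functions $\Phi_1$ and $\Phi_2$ are orthogonal, both in $L^2(\mu)$ and for the Dirichlet form. With $J=\int_0^\infty r^{2\alpha_j+n-2}e^{-r^2/2}dr$, we have
$$
\int\Phi_j^2\,d\mu=(2\alpha_j+n-1)J\,,\qquad\int|\nabla\Phi_j|^2d\mu=(\alpha_j^2+\la_j^A)J\,.
$$
By \eqref{defalpha}, $\alpha_j^2+\la_j^A=\alpha_j(2\alpha_j+n-1)$, so that
\begin{equation}\label{rayleigh}
\int|\nabla\Phi_j|^2d\mu=\alpha_j\int\Phi_j^2\,d\mu\,.
\end{equation}
After normalization, \eqref{BE} is exactly \eqref{FH}.\finbox

\subsection{A Poincar\'e inequality for two-valued functions}
We now give a form of Proposition \ref{propBE} in which no covering is prescribed. Let $d\gamma=e^{-|x|^2/2}dx$ on $\R^m$. For a two-valued function $\pm F$ with components $F_i$, we introduce the symmetric matrices
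$$
\sG_{ij}(F)=\int F_iF_j\,d\gamma\,,\qquad\sE_{ij}(F)=\int\nabla F_i\cdot\nabla F_j\,d\gamma\,.
$$

\begin{proposition}\label{proptrace}~\\
Let $\pm F\in W^{1,2}_{\rm loc}(\R^m)$ have values in $\R^2$, with $\int(|F|^2+|\nabla F|^2)\,d\gamma<\infty$. If $\sG(F)$ is invertible, then
\begin{equation}\label{trace}
\tr\big(\sG(F)^{-1}\sE(F)\big)\geq1\,.
\end{equation}
\end{proposition}

\textbf{Proof.}~\\
Multiplying by cutoff functions, we may assume that $F$ has compact support. We can also assume that it is Lipschitz. Indeed, $\xi\mapsto\xi^2/|\xi|$ induces a bi-Lipschitz map from $\mathbb C/\{\pm1\}$ onto $\mathbb C$, which turns $\pm F$ into an ordinary function $w\in W^{1,2}(\R^m,\mathbb C)$. There are Lipschitz functions $w_k$, supported in a fixed ball, such that $w_k\to w$ in $W^{1,2}$ and $|\{w_k\neq w\}|\to0$, see \cite[Section 6.6]{EG}. The integrands defining $\sG$ and $\sE$ for $w_k$ and for $w$ agree a.e. on $\{w_k=w\}$. They are bounded by a constant times $|w_k|^2+|\nabla w_k|^2$, which is equi-integrable. So both matrices converge.

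For Lipschitz $F$ with compact support, the set $\Om=\{F\neq0\}$ is open, and
$$
\OmC=\{(x,\xi)\in\Om\times\R^2\ :\ \xi=\pm F(x)\}
$$
is a double covering of it. The coordinates $\xi_1,\xi_2$ are antisymmetric. They belong to $\HA(\Om,\gamma)$, being the limits as $\delta\to0$ of the compactly supported Lipschitz functions $(1-\delta/|\xi|)_+\,\xi_j$. The components of $\sG(F)^{-1/2}\xi$ are orthonormal, and the sum of their energies is the left-hand side of \eqref{trace}. We conclude by Proposition \ref{propBE}.\finbox

\section{On two-valued Dirichlet minimizers}\label{s5}

Let $\pm\vp$ be a minimizer, $A$ a symmetric $N\times N$ matrix and $\chi\in C_c^\infty$. Comparing $\pm\vp$ with $\pm(1+t\chi A)\vp$ for small $t$, we obtain
\begin{equation}\label{outer}
\int\chi\sum_a\pa_a\vp\cdot A\,\pa_a\vp=-\int\sum_a\pa_a\chi\ \pa_a\vp\cdot A\vp\,.
\end{equation}
For $A=1$, this shows that $|\vp|^2$ is subharmonic.

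\subsection{Proof of Proposition \ref{propfreq}}

\paragraph{The lower bound.}~\\
By homogeneity, we may use $\chi=e^{-|x|^2/2}$ in \eqref{outer}. Since $x\cdot\nabla\vp=\alpha\vp$, we get
$$
\sE(\vp)=\alpha\,\sG(\vp)\,.
$$
Suppose that $\sG(\vp)$ has rank one. Then $\pm\vp=\pm|\vp|\,e$ for a fixed unit vector $e$. Comparing with the functions $\pm v\,e$, where $v$ is real and single-valued, we see that $|\vp|$ minimizes the ordinary Dirichlet integral. It is thus harmonic. It is also nonnegative and vanishes at the origin, so $\vp\equiv0$, which is excluded.

Hence $\sG(\vp)$ has two positive eigenvalues. Let $\pm F$ be the projection of $\pm\vp$ on the plane spanned by two corresponding eigenvectors. Then $\sE(F)=\alpha\,\sG(F)$, and \eqref{trace} gives $2\alpha\geq1$.

By Theorem \ref{thAlm} (c) and (d), it follows that any minimizer $\pm\vp$, homogeneous or not, satisfies
\begin{equation}\label{freq}
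\nu(x_0,r)\geq\tfrac12\quad\mbox{for all } x_0\in\pa Z\,,\ \mbox{ where } Z=\{\vp=0\}\,.
\end{equation}
Here $\pa Z$ is the boundary of $Z$ relative to the domain of $\vp$.

\paragraph{The case $\alpha=\frac12$.}~\\
Let $P$ be the linear space of directions in which $\pm\vp$ is translation invariant. Then $P\subset Z$ and $P\neq\R^m$.

Let $x_0\in\pa Z$. Since $H(x_0,r)=O(r^m)$ as $r\to\infty$, \eqref{logH} and the monotonicity of $\nu$ give $\nu(x_0,r)\leq\frac12$. By \eqref{freq}, $\nu(x_0,\cdot)\equiv\frac12$. So $\pm\vp$ is homogeneous of degree $\frac12$ about both $0$ and $x_0$, which gives
$$
\pm\vp(tx+(1-t)x_0)=\pm\vp(tx)\quad\mbox{for all } t>0\,,\ x\in\R^m\,.
$$
Thus $x_0\in P$, and we have shown that $\pa Z\subset P$.

The codimension of $P$ is not $1$, because $t\mapsto t^{1/2}$ is not harmonic. Hence $\R^m\setminus P$ is connected, and $\pa Z\subset P$ implies $Z=P$. If the codimension were at least $3$, then $\R^m\setminus P$ would be simply connected, and $\vp$ would have a single-valued harmonic branch there. This branch, being continuous, would extend to an entire harmonic function homogeneous of degree $\frac12$, which is impossible.

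Therefore $P=\{z=0\}$ after a rotation, and separation of variables gives $\pm\vp=\pm{\rm Re}(cz^{1/2})$. By Theorem \ref{thAlm} (b), the function
$$
\sum_j(\pa_z\vp_j)^2=\frac1{16z}\sum_jc_j^2
$$
is annihilated by $\pa_{\bar z}$ in the sense of distributions. This forces $\sum_jc_j^2=0$.\finbox

\subsection{Proof of Theorem \ref{thDir}}
Write $f=\{h+\vp,h-\vp\}$. Since $h$ is harmonic, only $\pm\vp$ has to be considered, and we may assume that $\vp\not\equiv0$. Let $\mathcal E=\int_{B_1}|\nabla\vp|^2$ and $\delta(x)=\dist(x,Z)$. Below, $C$ depends only on $m$.

Let $x\in B_{1/2}$ with $0<\delta(x)\leq\frac1{16}$, and let $x_0\in Z$ be a nearest point. Then $x_0\in\pa Z$. By \eqref{freq} and \eqref{logH}, the function $r^{-m}H(x_0,r)$ is nondecreasing, and $H(x_0,\frac14)\leq\frac12\mathcal E$. Since $|\vp|^2$ is subharmonic,
$$
\sup_{B_{r/2}(x_0)}|\vp|^2\leq Cr^{1-m}H(x_0,r)\leq C\mathcal Er\qquad\mbox{for } r\leq\tfrac14\,.
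$$
We take $r=4\delta(x)$. The ball $B_{\delta(x)}(x)$ is contained in $B_{r/2}(x_0)$, and $\vp$ has a harmonic branch on it. The interior gradient estimate gives
\begin{equation}\label{decay}
|\vp(x)|^2\leq C\mathcal E\,\delta(x)\,,\qquad|\nabla\vp(x)|^2\leq\frac{C\mathcal E}{\delta(x)}\,.
\end{equation}
If instead $\delta(x)>\frac1{16}$, the mean value inequality for a harmonic branch gives $|\nabla\vp(x)|^2\leq C\mathcal E$.

Now let $x,y\in B_{1/2}$ with $t=|x-y|\leq\frac1{48}$. If $\delta(x)\leq2t$, then $\delta(y)\leq3t$, and \eqref{decay} gives $|\vp(x)|+|\vp(y)|\leq C(\mathcal Et)^{1/2}$. If $\delta(x)>2t$, then $\delta\geq t$ on the segment $[x,y]$, and we integrate the gradient bound along a branch. In both cases,
$$
\min_\pm|\vp(x)\pm\vp(y)|\leq C(\mathcal Et)^{1/2}\,.
$$
For larger $t$, we subdivide the segment. This proves \eqref{holder}.

Finally, for large $s$, the set $\{|\nabla\vp|>s\}\cap B_{1/2}$ is contained, up to a null set, in $\{\delta<C\mathcal Es^{-2}\}$. By Theorem \ref{thMink}, its measure is $O(s^{-4})$. Scaling and a covering argument give $|\nabla f|\in L^{4,\infty}_{\rm loc}(B_1)$.\finbox

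\section{The case of equality in Theorem \ref{thFH}}\label{s6}

Equality holds for the trivial covering of $\Sp^n$. For the covering defined by $z^{1/2}$, the real and imaginary parts of $z^{1/2}$ are eigenfunctions with exponent $\frac12$. So $\alpha_2\leq\frac12$, and \eqref{FH} is again an equality.

Conversely, assume that $M=\Sp^n$ and $\alpha_1+\alpha_2=1$. Let $m=n+1$ and let $\pm\Phi=\pm(\Phi_1,\Phi_2)$ be given by \eqref{defPhi}, extended by zero. As a limit of compactly supported Lipschitz two-valued functions, it belongs to $W^{1,2}_{\rm loc}(\R^m)$.

\subsection{A scaling argument}
Let $\pm F\in W^{1,2}_{\rm loc}(\R^m)$ coincide with $\pm\Phi$ outside a ball $B$, and set
$$
T_{ij}=\int_B\big(\nabla F_i\cdot\nabla F_j-\nabla\Phi_i\cdot\nabla\Phi_j\big)\,dx\,.
$$

\begin{lemma}\label{lemscale}~\\
If $\alpha_1=\alpha_2$, then $T_{11}+T_{22}\geq0$. If $\alpha_1<\alpha_2$, then $T_{11}\geq0$.
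\end{lemma}

\textbf{Proof.}~\\
Define $\sG_R$ and $\sE_R$ like $\sG$ and $\sE$, but with the weight $e^{-|x|^2/2R^2}$. After a dilation, \eqref{trace} becomes
\begin{equation}\label{traceR}
\tr\big(\sG_R(F)^{-1}\sE_R(F)\big)\geq R^{-2}\,.
\end{equation}
Let $A={\rm diag}(\alpha_1,\alpha_2)$. By homogeneity and \eqref{rayleigh},
$$
\sG_R(\Phi)={\rm diag}(\eps_1^{-1},\eps_2^{-1})\,,\qquad\sE_R(\Phi)=R^{-2}A\,\sG_R(\Phi)\,,
$$
where $\eps_j=c_jR^{-m-2\alpha_j}$ and $c_j>0$ depends only on $m$ and $\alpha_j$. As $R\to\infty$,
$$
\sG_R(F)=\sG_R(\Phi)+O(1)\,,\qquad\sE_R(F)=\sE_R(\Phi)+T+o(1)\,.
$$
We multiply both matrices on the left and on the right by $Y={\rm diag}(\eps_1^{1/2},\eps_2^{1/2})$, which does not change the trace in \eqref{traceR}. Since $\eps_2=O(\eps_1)$, they become $1+O(\eps_1)$ and $R^{-2}A+YTY+o(\eps_1)$. Using $\tr A=1$, we find
$$
\tr\big(\sG_R(F)^{-1}\sE_R(F)\big)=R^{-2}+\eps_1T_{11}+\eps_2T_{22}+o(\eps_1)\,.
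$$
Hence $T_{11}+(\eps_2/\eps_1)T_{22}\geq o(1)$. The ratio $\eps_2/\eps_1$ equals $1$ if $\alpha_1=\alpha_2$, and tends to $0$ otherwise.\finbox

\subsection{End of the proof}

\paragraph{The case $\alpha_1<\alpha_2$.}~\\
Let $v$ be equal to $|\Phi_1|$ outside $B_1$, and to its harmonic replacement in $B_1$. Let $\chi$ be smooth, with $\chi=0$ on $B_2$ and $\chi=1$ outside $B_3$. We define
$$
\pm F=\pm(v,0)\ \mbox{ in } B_2\,,\qquad\pm F=\pm(\Phi_1,\chi\Phi_2)\ \mbox{ outside } B_1\,.
$$
The two definitions agree on $B_2\setminus B_1$. Lemma \ref{lemscale} gives $\int_{B_1}|\nabla v|^2\geq\int_{B_1}|\nabla|\Phi_1||^2$, so $|\Phi_1|=v$ is harmonic in $B_1$.

A nonzero, nonnegative, homogeneous harmonic function is constant. Therefore $\alpha_1=0$, $\alpha_2=1$, and $|\phi_1|$ is equal to a positive constant a.e. on $\Sp^n$. So $\Om$ has full measure, and the sign of $\phi_1$ trivializes the covering. This is case (i).

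\paragraph{The case $\alpha_1=\alpha_2=\frac12$.}~\\
By Lemma \ref{lemscale}, $\pm\Phi$ is a minimizer on $\R^m$. Proposition \ref{propfreq} shows that, after a rotation and possibly a change of sign of $\phi_2$,
$$
(\phi_1+i\phi_2)^2=\kappa z\quad\mbox{a.e. on }\Sp^n\,,
$$
for some $\kappa>0$. The left-hand side vanishes outside $\Om$, so $\Om$ has full measure. The function $\phi_1^2+\phi_2^2=\kappa|z|$ is smooth on $\Om$, so $\Om\subset\{z\neq0\}$. Finally, the antisymmetric function $\kappa^{-1/2}(\phi_1+i\phi_2)$ identifies $\OmC$ with the covering defined by $z^{1/2}$. This is case (ii), and Theorem \ref{thFH} is proved.\finbox

\section{Application to minimal partitions and further remarks}\label{s7}

\subsection{Back to $3$-partitions}
The next statement is known, see \cite{SW,ST,OV}. We include it to show how the value $3/2$ follows from \eqref{FH} with no knowledge of the branch set.

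\begin{corollary}\label{cor32}~\\
Let $\pm U\not\equiv0$ be a real two-valued $C^1$ function on $\R^{n+1}$, homogeneous of degree $\beta>1$, whose branches are harmonic where $\nabla U\neq0$. Then $\beta\geq\frac32$.
\end{corollary}

\textbf{Proof.}~\\
Let $\Om=\Sp^n\cap\{\nabla U\neq0\}$, covered by the graph of $\pm\nabla U$. Each component $\phi=\pa_aU$ is an antisymmetric solution of the eigenvalue equation with exponent $\beta-1$, and it tends to $0$ at $\pa\Om$. Testing the equation with the compactly supported function $\phi_\delta={\rm sign}(\phi)(|\phi|-\delta)_+$ bounds $\int|\nabla\phi_\delta|^2$ uniformly in $\delta$. So $\phi\in\HA$.

If all these components were proportional, $U$ would depend on one variable, which is impossible for $\beta>1$. Hence $\alpha_1\leq\alpha_2\leq\beta-1$, and \eqref{FH} gives the result.\finbox\\

By the regularity theory of optimal partitions (see \cite{CL} and the survey \cite{OVs}), the suitably normalized ground states of a minimal $3$-partition of $\Sp^n$ extend to such a function $\pm U$. Its degree is the characteristic exponent of the cells. Three equal lunes have exponent $\frac32$, so the minimal energy is $\frac32(n+\frac12)$. For $n=2$, this is the value $\frac{15}4$ of \cite{HHOT}.

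\subsection{A bound in terms of the diameter}
Lemma \ref{twopoint} also gives the analogue for double coverings of the estimate of Zhong and Yang \cite{ZY}.

\begin{proposition}~\\
Let $M$ be closed and connected, with $\Ric\geq0$ and diameter $D$. For every double covering of an open subset of $M$,
$$
\la_1^A+\la_2^A\geq\frac{\pi^2}{2D^2}\,.
$$
\end{proposition}

\textbf{Proof.}~\\
As in Section \ref{s3}, we may assume that the open set has smooth boundary. Let $0<\kappa<\pi/2D$ and
$$
\omega(d)=\frac{\sin\kappa d}{\kappa}-\eps\,(1-\cos\kappa d)\,,
$$
which satisfies \eqref{condomega} for small $\eps>0$. Since $\omega'''=-\kappa^2\omega'$, the function $2(\omega'^2-1)-4\omega\omega''-2\kappa^2\omega^2$ is constant, and it vanishes at $0$. With $K=0$, \eqref{key} reads $\la_1^A+\la_2^A\geq2\kappa^2$. We let $\kappa\to\pi/2D$.\finbox\\

Equality holds for the connected double covering of a circle, and asymptotically for flat tori which collapse to it.

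\subsection{What is not proved}
The argument uses that the structure group is $\{\pm1\}$. The bound \eqref{la2} fails for general magnetic fields: the monopole of degree one on $\Sp^2$ has the double eigenvalue $\frac12<\frac34$. For the same reason, we obtain nothing on the optimal exponent for $Q$-valued minimizers with $Q\geq3$. We have determined the equality cases of \eqref{FH} only on the round sphere. Finally, we make no claim on Bishop's conjecture for the sum of three eigenvalues, on minimal $k$-partitions for $k\geq4$, or on the hexagonal conjecture discussed at the end of \cite{HHOT}.

\end{document}
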